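# Optimal rates and Gaussian fluctuations in the stochastic homogenization of fully nonlinear elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $F(D^2u^\varepsilon,x/\varepsilon)=f$, where $F$ is uniformly elliptic, smooth and convex in the Hessian, and random with a finite range of dependence. We prove that the homogenization error is $O(\varepsilon)$ in every dimension $d\ge2$, which is optimal. We identify its leading term and, for $d=2,3$, its Gaussian fluctuations. We also show that the effective operator is smooth, and construct correctors of optimal growth. For linear equations we obtain the optimal rate and the Gaussian scaling limit of the invariant measure, and optimal bounds on the approximate correctors with nearly Gaussian tails.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, let $\mathbb S^d$ be the symmetric matrices, and write $A:M=\operatorname{tr}(AM)$. Fix $0<\lambda\le\Lambda$, $\gamma_0\in(0,1]$ and constants $K_k$. Let $\Omega$ be the set of functions $F:\mathbb S^d\times\mathbb R^d\to\mathbb R$ such that:

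- $F(\cdot,x)$ is smooth and convex, and $\lambda I\le D_MF\le\Lambda I$;
- $\|F(M,\cdot)\|_{C^{0,\gamma_0}(\mathbb R^d)}\le K_0(1+|M|)$;
- $\|D_M^kF(M,\cdot)\|_{C^{0,\gamma_0}(\mathbb R^d)}\le K_k(1+|M|)^{K_k}$ for $k\ge1$.

The set $\Omega$ is compact under locally uniform convergence. Let $\mathcal F(V)$ be the $\sigma$-algebra generated by $F(\cdot,x)$, $x\in V$. We fix a law $\mathbb P$ on $\Omega$ that is invariant under $\mathbb Z^d$-translations, and under which $\mathcal F(V)$ and $\mathcal F(V')$ are independent whenever $\operatorname{dist}(V,V')\ge1$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$ and $\bar F$ for the effective operator.

The linear case $F=A(x):M$ is exactly the setting of Armstrong, Fehrman and Lin [AFL]. A nonlinear example is the entropy-regularized Bellman operator $\log\sum_{i\le N}\exp(A_i(x):M+h_i(x))$.

### 1.2 Previous results

Qualitative homogenization is due to Papanicolaou–Varadhan [PV] and Yurinskiĭ for linear equations, and to Caffarelli–Souganidis–Wang [CSW] in general.

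**Nonlinear equations.** Caffarelli and Souganidis [CS] proved a subalgebraic rate. Armstrong and Smart [AS] proved a rate $\varepsilon^\alpha$ with a small, unspecified $\alpha>0$. To our knowledge this is still the best result, even for smooth convex $F$.

**Linear equations with finite range of dependence.** In [AFL], averages of the invariant density $m$ and of $mA$ are shown to converge at a small algebraic rate. The optimal rate is left to a future renormalization theory. Huang and Ma [HM] extend algebraic rates to degenerate coefficients.

**Linear equations with a product structure.** Here the Efron–Stein inequality gives more.

- Armstrong and Lin [AL] bound the approximate correctors at the optimal scale, up to a logarithm for $d=2$, with stretched exponential tails. They ask whether renormalization can give optimal stochastic integrability.
- For i.i.d. lattice environments, Guo and Tran [GT1, GT2] obtain optimal variance decay of the semigroup for $d\ge3$, and the rate $R^{-d/2}\log R$ for the invariant measure. Their Dirichlet error is $\varepsilon$ for $d\ge3$. For $d=2$ it is $\varepsilon|\log\varepsilon|^{2+}$, and they leave the optimal rate open.
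- In the same model, Guo, Sprekeler and Tran [GST] use reflection symmetry to obtain $\varepsilon^{3/2}$ for $d=3$ and $\varepsilon^2|\log\varepsilon|$ for $d\ge4$.

We know of no earlier scaling limit for the fluctuations of solutions or of the invariant measure in this generality, even for linear equations.

### 1.3 New results

Below, $p<\infty$ is arbitrary and $\mathcal W$ is standard white noise on $\mathbb R^d$.

**Theorem 1 (Dirichlet problem).** *The operator $\bar F$ is convex and $C^\infty$. Let $U$ be a smooth bounded domain, let $f,u_b\in C^\infty(\bar U)$, and let*
$$F(D^2u^\varepsilon,x/\varepsilon)=f=\bar F(D^2\bar u)\ \text{ in }U,\qquad u^\varepsilon=\bar u=u_b\ \text{ on }\partial U.$$
*Let $\mathcal Gh$ denote the solution $w$ of $-D\bar F(D^2\bar u):D^2w=h$ with zero boundary values. There are continuous functions $\mathbf c$ and $\sigma\ge0$, depending only on $\mathbb P$, such that $u_1:=\mathcal G[\mathbf c(D^2\bar u,D^3\bar u)]$ satisfies, for $\varepsilon\le1$ and every $\delta>0$,*
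$$\Big\|\sup_U|u^\varepsilon-\bar u-\varepsilon u_1|\Big\|_p\le C\begin{cases}\varepsilon^{d/2},&d=2,3,\\ \varepsilon^{2-\delta},&d\ge4.\end{cases}$$
*In particular, $\|\sup_U|u^\varepsilon-\bar u|\|_p\le C\varepsilon$ in every dimension. For $d=2,3$,*
$$\varepsilon^{-d/2}(u^\varepsilon-\bar u-\varepsilon u_1)\longrightarrow\mathcal G[\sigma(D^2\bar u)\mathcal W]\quad\text{in law in }C(\bar U).$$

The central object is the parabolic cell problem
$$\partial_tu=F(M+D^2u,x)\ \text{ in }(0,\infty)\times\mathbb R^d,\qquad u(0,\cdot)=0,\qquad v:=\partial_tu.\tag{1.1}$$
Let $\bar p_t$ be the heat kernel of $D\bar F(M):D^2$. For $R\ge2$, let $\omega_d(R)$ equal $R$, $R^{1/2}$, $(\log R)^{1/2}$ and $1$ for $d=2$, $d=3$, $d=4$ and $d\ge5$ respectively.

**Theorem 2 (cell problem and correctors).** *The following hold with constants locally uniform in $M$.*

*(a) For $t\ge1$, $\|v(t,x)-\bar F(M)\|_p\le Ct^{-d/4}$. As $R\to\infty$, the finite-dimensional distributions of $R^{d/2}(v(R^2t,Rx)-\bar F(M))$ converge to those of $\sigma(M)(\bar p_t*\mathcal W)(x)$.*

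*(b) There is a solution of $F(M+D^2\phi,x)=\bar F(M)$ in $\mathbb R^d$ with stationary Hessian and*
$$\Big\|\inf_{l\text{ affine}}R^{-d/2}\|\phi-l\|_{L^2(B_R)}\Big\|_p\le C\omega_d(R).$$

For $F=A(x):M$, let $P_t$ be the semigroup of $A:D^2$ and let $\bar A$ be the homogenized matrix. Let $m$ be the stationary invariant density of mean one. Put
$$\Xi=m(A-\bar A),\qquad\mathcal R=-D^2(\bar A:D^2)^{-1},\qquad\varphi_R=R^{-d/2}\varphi(\cdot/R).$$
The norm $\|X\|_{(s)}=\sup_{p\ge2}p^{-1/s}\|X\|_p$ measures tails of the form $\exp(-\tau^s)$.

**Theorem 3 (linear equations).**

*(a) For every $s<2$, $\|P_tA(x)-\bar A\|_{(s)}\le Ct^{-d/4}$. The bounded solution of $R^{-2}\chi-A:D^2\chi=A-\bar A$ satisfies $\|\chi(x)\|_{(s)}\le C\omega_d(R)$.*

*(b) For every integer $R\ge1$,*
$$\Big\|R^{-d}\int_{[0,R]^d}m-1\Big\|_p+\Big\|R^{-d}\int_{[0,R]^d}mA-\bar A\Big\|_p\le CR^{-d/2}.$$
*There is an $\mathbb S^d$-valued white noise $\mathbf W$, with constant and possibly degenerate covariance, such that*
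$$\int\varphi_R\,(m-\mathbb Em)\to\mathbf W(\mathcal R\varphi),\qquad\int\Phi_R:(\Xi-\mathbb E\Xi)\to\mathbf W(\Phi)$$
*jointly in law, for all bounded, compactly supported scalar $\varphi$ and matrix-valued $\Phi$ in $H^{1/4}$.*

**Sharpness.** For $F=\operatorname{tr}M+h(x)$ we have $v(t)=e^{t\Delta}h$. If $h$ has nonzero integrated covariance, then $\sigma>0$ and the rates in Theorem 2 are attained. For $A=a(x)I$, the density $m$ is a multiple of $1/a$, so $R^{-d/2}$ is attained. Periodic linear equations satisfy our hypotheses, and their Dirichlet error is in general exactly of order $\varepsilon$ [GTY]. A nondegenerate Gaussian limit excludes $s>2$ in Theorem 3(a).

**Scope.** Nonsmooth Bellman and Isaacs operators are not covered. Our constants depend on $\mathbb P$ through one compactness argument. Nearly Gaussian tails are claimed only in Theorem 3(a).

### 1.4 Method

The function $v$ solves the linearized equation, whose coefficients depend on $u$. They have no a priori mixing rate and no uniform regularity. The $W^{2,\epsilon}$ estimate shows only that they are close *in measure* to a finite-range field, which is too weak for equations in nondivergence form.

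Section 3 overcomes this with a qualitative argument at one fixed scale, followed by a flatness iteration in the spirit of [S, ASS]. Section 4 then writes $v$ as a sum over dyadic times of local increments, each smaller than $v$ by a power of the scale. This yields both the optimal rate and the Gaussian limit.

We borrow several ideas:

- renormalization and semigroup decompositions from the divergence-form theory [GO, AKM];
- large-scale regularity from [AvL, AL];
- the use of linearized equations from the nonlinear divergence-form works [AFK, FN];
- the homogenization commutator [DGO], of which $\Xi$ is the analogue.

## 2. Tools

### 2.1 Conventions

Constants may depend on $\mathbb P$, on the data, and on fixed parameters such as $p$ and $\delta$. They are uniform in $x$ and for $M$ in bounded sets. We usually suppress $M$. The exponents $\alpha,\beta,\gamma>0$ are small and depend only on $d,\lambda,\Lambda,\gamma_0$; we may decrease $\beta$ finitely many times.

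We write $Q_\rho(t,x)=(t-\rho^2,t]\times B_\rho(x)$ and use parabolic Hölder norms. Elliptic problems are regarded as time-independent parabolic ones. The *flatness* of $z$ is
$$\mathcal E(z;\rho)=\rho^{-2}\inf_{l\text{ affine in }x}\ \sup_{Q_\rho}|z-l|.$$
We write $\mathcal E(z;x,\rho)$ to display the center.

A field is *stationary* if $X(x+k;F)=X(x;F(\cdot,k+\cdot))$ for $k\in\mathbb Z^d$. Its mean is $\langle X\rangle=\mathbb E\int_{[0,1]^d}X$.

**Domination.** Given a large parameter $t$, we write $X\prec a$, or $X=O_\prec(a)$, if
$$\|X\|_p\le C_{p,\delta}\,t^\delta a\qquad\text{for all }p<\infty,\ \delta>0.$$
For fields this is meant uniformly in the point. We write $X\prec_\gamma a$ if the $C^\gamma$ norm of $X$ on unit cylinders is $\prec a$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(t^{-n})$ for every $n$.

We use the following elementary facts freely.

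- Domination is preserved by products, by integration against deterministic weights, and by maxima over $t^C$ variables.
- If $X\prec a$, then for each $\delta>0$, $|X|\le t^\delta a$ w.o.p. The converse holds when $|X|\le t^Ca$ deterministically.
- Call a field *tame* if it and the derivatives in use have deterministic Hölder bounds $Ct^C$ in all their arguments. For tame fields, a fine net shows that domination by a power of $t$ passes to suprema over sets of diameter $t^C$.

**Locality.** A field $X$ is *$r$-local* if $|X|\le Cr^C$ and
$$|X(x;F)-X(x;\tilde F)|\le Cr^Ce^{-c\ell/r}\quad\text{whenever }F=\tilde F\text{ on }\mathbb S^d\times B_\ell(x).$$
Let $F^{x,\ell}\in\Omega$ be $F$ composed, in the space variable, with the projection onto $\bar B_\ell(x)$. Then $X^\ell(x):=X(x;F^{x,\ell})$ is $\mathcal F(\bar B_\ell(x))$-measurable.

### 2.2 Known estimates

A *coefficient field* is a locally Hölder map $\mathbf b$ with $\lambda I\le\mathbf b\le\Lambda I$. The operator $L_{\mathbf b}=\mathbf b:D^2$ acts entrywise on matrices. The difference of two solutions $w_1,w_2$ of the nonlinear equation solves a linear equation with coefficient field
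$$\mathbf b[w_1,w_2]=\int_0^1D_MF\big(M+\tau D^2w_1+(1-\tau)D^2w_2,\cdot\big)\,d\tau.$$

We use the Krylov–Safonov, Alexandrov–Bakelman–Pucci (ABP) and Schauder estimates in their elliptic and parabolic forms [CC, L]. By scaling, Schauder constants are polynomial in $[\mathbf b]_\gamma$. We also use the following four results.

**(E1) Barriers.** If $|\partial_\tau z-L_{\mathbf b}z|\le a(\tau)$ in $(0,t]\times B_\ell$, then
$$|z(t,0)|\le\sup_{B_\ell}|z(0,\cdot)|+\int_0^ta+Ce^{-c\ell^2/t}\sup|z|.$$
If $|\mu z-L_{\mathbf b}z|\le a$ in $B_\ell$, then $|z(0)|\le a/\mu+Ce^{-c\ell\sqrt\mu}\sup|z|$.

**(E2) Evans–Krylov theory** ([CC, Ch. 8–9], [W], [L, Ch. XIV]). If $\partial_tw-F(M+D^2w,x)=g$ in $Q_2$, then
$$\|w\|_{C^{2,\gamma}(Q_1)}\le C\big(1+\sup_{Q_2}|w|+\|g\|_{C^\gamma(Q_2)}\big).$$
The same estimate holds up to $t=0$ for zero initial data. The Cauchy and Dirichlet problems have classical solutions, which are smooth if the operator and data are smooth. This is our only use of convexity.

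**(E3) The $W^{2,\epsilon}$ estimate** ([CC, Lemma 7.8], rescaled). Let $L_{\mathbf b}z=g$ in $B_{4\rho}$, with $\mathcal E(z;4\rho)+\rho^{-1}\|g\|_{L^d(B_{4\rho})}\le a$. Then for $K\ge1$,
$$\big|\{x\in B_\rho:\ \sup_{\ell\le\rho}\mathcal E(z;x,\ell)>Ka\}\big|\le CK^{-\beta}|B_\rho|.$$

**(E4) Armstrong–Smart** [AS, Theorem 1.1]. Let $G$ be a uniformly elliptic, $\mathbb Z^d$-stationary operator with unit range of dependence and $|G(0,\cdot)|\le K$. Let $G(D^2w,x)=\bar G(0)$ in $B_R$, with $w=0$ on $\partial B_R$. For every $d'<d$,
$$\mathbb P\big[\sup|w|>CR^{2-\alpha_0}\big]\le C\exp(-R^{d'}).$$
Here $\alpha_0>0$ depends only on $d',d,\lambda,\Lambda$, and $C$ depends in addition only on $K$. In [AS] the Hölder exponent in $x$ exceeds $1/2$. The constants do not depend on this regularity, so our case follows by mollifying in $x$.

### 2.3 Three lemmas

**Lemma 4 (sums of local fields).** *Let $p\ge2$.*

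*(a) Suppose $X$ has radius $\ell\ge1$, meaning that each $X(y)$ is centered and $\mathcal F(\bar B_\ell(y))$-measurable. Then*
$$\Big\|\int X\Big\|_p\le C\ell^{d/2}\Big(\int\|X(y)\|_p^2\,dy\Big)^{1/2}.$$

*(b) Let $X$ be $r$-local with $X\prec r^{-a}$, and let $\delta>0$. Then $X-\mathbb EX=\sum_j\zeta_j$, where $\zeta_j$ is bounded, has radius $\ell_j$, and*
$$\sum_j\ell_j^{d/2}\sup_y\|\zeta_j(y)\|_p\le Cr^{d/2-a+\delta}.\tag{2.1}$$
*In particular, $\|\int\varphi\,(X-\mathbb EX)\|_p\le Cr^{d/2-a+\delta}\|\varphi\|_{L^2}$.*

*(c) Let $\zeta_j$ be bounded stationary fields of radii $\ell_j$ for which the sum in (2.1) is finite. Put $\xi(\varphi)=\sum_j\int\varphi\zeta_j$. Then there is $\sigma\ge0$ such that $\xi(\varphi_R)\to\sigma\mathcal W(\varphi)$ in law for all $\varphi\in L^2$. The same holds for vector-valued fields, with a covariance matrix in place of $\sigma^2$.*

*Proof.* (a) For fixed $y$, the variables $X(y+k)$, $k\in3\ell\mathbb Z^d$, are independent. Apply the Marcinkiewicz–Zygmund inequality, integrate over $y\in[0,3\ell)^d$, and use Cauchy–Schwarz.

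(b) Take $\ell_j=2^jr^{1+\delta/d}$, and center the fields $X^{\ell_0}$ and $X^{\ell_j}-X^{\ell_{j-1}}$.

(c) For a finite sum and $\varphi\in C_c$, this is the central limit theorem for bounded, finitely dependent arrays. By (a), truncating the sum and approximating $\varphi$ cause errors that are small in $L^2(\mathbb P)$, uniformly in $R$. ∎

For a time-independent coefficient field $\mathbf b$ and bounded $g$, let $R^{\mathbf b}_\mu g$ be the bounded solution of $\mu w-L_{\mathbf b}w=g$ in $\mathbb R^d$. Put $\|g\|_*=\langle|g|^{d+1}\rangle^{1/(d+1)}$.

**Lemma 5 (invariant mean).** *Let $\mathbf b$ and $g$ be stationary, with $g$ bounded. As $\mu\to0$, $\mu R^{\mathbf b}_\mu g$ converges in $\|\cdot\|_*$ to a deterministic constant $\pi(g)$. The functional $\pi$ is linear and positive, with $\pi(1)=1$ and $|\pi(g)|\le C(d,\lambda,\Lambda)\|g\|_*$. If $w$ is stationary and $w$, $D^2w$ are bounded, then $\pi(L_{\mathbf b}w)=0$.*

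*Proof.* Split $g$ over cubes of side $\mu^{-1/2}$. The ABP estimate and (E1) give
$$|\mu R_\mu g(x)|^{d+1}\le C\mu^{d/2}\int e^{-c\sqrt\mu|x-y|}|g(y)|^{d+1}\,dy.$$
Hence $\|\mu R_\mu g\|_*\le C\|g\|_*$. By the mean ergodic theorem for resolvents in a reflexive space [Y, §VIII.4], $\mu R_\mu g$ converges to some $h$ with $R_1h=h$. Thus $h$ is bounded and $L_{\mathbf b}h=0$. It is constant in $x$ by Krylov–Safonov, and deterministic by ergodicity. Finally, $\mu R_\mu L_{\mathbf b}w=\mu(\mu R_\mu w-w)\to0$. ∎

Let $Q=J\times B_\rho(x)$, where $J$ is a time interval of length at most $\rho^2$. We say that $\mathbf b$ is *$\eta$-homogenized on $Q$* if there are a constant coefficient field $\bar{\mathbf b}$ and $\chi\in C^2(B_\rho(x);\mathbb S^d)$ with
$$|\chi|\le\eta\rho^2,\qquad\rho^{-d-2}\int_Q|\mathbf b+L_{\mathbf b}\chi-\bar{\mathbf b}|^{d+1}\le\eta^{d+1}.$$
A random $\mathbf b$ is *regular at scale $r$* around a point if, with $r$ as the large parameter:

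- $\mathbf b\prec_\gamma1$;
- for all $\eta,\delta>0$, w.o.p. $\mathbf b$ is $\eta$-homogenized on $Q_\rho$ for all dyadic $\rho\in[r^\delta,r]$.

**Lemma 6 (approximation and regularity).**

*(a) Let $\mathbf b$ be $\eta$-homogenized on $Q$. Let $\partial_tz=L_{\mathbf b}z$ and $\partial_th=L_{\bar{\mathbf b}}h$ in $Q$, with $z=h$ on the parabolic boundary. Then*
$$|z-h|\le C\eta^\beta\big(\sup_Q|z|+\rho^\gamma[z]_{\gamma,Q}\big).$$

*(b) There is $C_0$ with the following property. For each $\theta\in(0,1/4]$ there is $\eta>0$ such that, if $\mathbf b$ is $\eta$-homogenized on $Q_\rho$ and $\partial_tz-L_{\mathbf b}z=g$ there, then*
$$\mathcal E(z;\theta\rho)\le C_0\,\mathcal E(z;\rho)+C\theta^{-2}\sup_{Q_\rho}|g|.$$

*(c) Let $\mathbf b$ be regular at scale $r$, and let $a$ be a power of $r$. Suppose that $z$ is tame, $\partial_tz-L_{\mathbf b}z=g$, $z\prec r^2a$ and $g\prec_\gamma a$ in $Q_r$. Then $D^2z\prec_\gamma a$ at the center. If this holds around every spatial point, then also $Dz\prec ra$.*

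*Proof.* (a) We use Evans's perturbed test function argument, as in [AFL, §3]. Normalize so that $Q=(0,\tau]\times B_1$ and the bracket equals one. Suppose $\omega:=\max(z-h)>0$.

Let $(t_0,x_0)$ maximize $z-h-\omega t/2$. Both $z$ and $h$ are Hölder up to the boundary, so $Q_\varrho(t_0,x_0)\subset Q$ with $\varrho=c\omega^C$. Let $H$ be the second-order parabolic Taylor polynomial of $h$ at $(t_0,x_0)$, and let $N=D^2H$. Then $|N|\le C\varrho^{-2}$, and $|h-H|\le C(r/\varrho)^3$ on $Q_r(t_0,x_0)$ for $r\le\varrho/2$.

For a small $c_1>0$, the function
$$\psi=z-H-N:\chi-\omega t/2-c_1\omega\big(|x-x_0|^2+t_0-t\big)$$
satisfies $(\partial_t-L_{\mathbf b})\psi\le N:(\mathbf b+L_{\mathbf b}\chi-\bar{\mathbf b})$. The ABP estimate in $Q_r(t_0,x_0)$ gives
$$c_1\omega r^2\le C(r/\varrho)^3+C\eta\varrho^{-2}.$$
Taking $r=c\omega\varrho^3$ yields $\omega^3\varrho^8\le C\eta$. The bound for $h-z$ is symmetric.

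(b) Subtract from $z$ the best affine function, and the solution with source $g$ and zero boundary values. Apply Krylov–Safonov, then (a) on $Q_{\rho/2}$, and then the interior $C^{1,1}$ bound for $h$. Choose $\eta$ with $\theta^{-2}\eta^\beta\le1$.

(c) Choose a dyadic $\theta$ with $C_0\le\theta^{-\delta}$, and iterate (b) from $r$ down to $r^\delta$. W.o.p. this gives $\mathcal E(z;2)\le r^{C\delta}a$. Now apply Schauder's estimate. The gradient bound follows by interpolation. ∎

## 3. Homogenization of the linearized equation

Let $u,v$ be as in (1.1), and set
$$A(t,x)=D_MF(M+D^2u(t,x),x),\qquad\text{so that}\qquad\partial_tv=L_Av.$$
In the linear case this is the given field $A(x)$.

**Lemma 7.** *We have $|v|\le C$. For $t\ge1$, $k\ge0$ and $j\le2$, the fields $D^j\partial_M^ku(t)$ and $D^j\partial_M^kv(t)$ are tame and $\sqrt t$-local. Moreover,*
$$u(t)-t\bar F(M)\prec t^{1-2\alpha},\qquad v(t)-\bar F(M)\prec_\gamma t^{-2\alpha}.\tag{3.1}$$

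*Proof.* Comparison gives $|v|\le\sup|F(M,\cdot)|$. By (E2), the $C^{2,\gamma}$ norm of $u$ up to time $t$ is at most $Ct$. The implicit function theorem in Hölder spaces shows that $u$ is smooth in $M$. Differentiating the equation, and applying the maximum principle and Schauder's estimate inductively, gives polynomial $C^{2,\gamma}$ bounds for $\partial_M^ku$ and, at times $t\ge1$, for $\partial_M^kv$.

Locality of $u$ follows from (E1). Interpolation with the polynomial bounds extends it to the derivatives.

Let $w$ be given by (E4) with $G=F(M+\cdot,\cdot)$ and $R=t^{1/2+\delta}$. Then $u-t\bar F(M)-w$ solves a homogeneous linear equation in $B_R$. For small $\delta$, (E1) gives $u(t)-t\bar F(M)\prec t^{1-\beta}$. By Krylov–Safonov,
$$v(t)=h^{-1}\big(u(t)-u(t-h)\big)+O\big((h/t)^{\gamma/2}\big).$$
Take $h=t^{1-\beta/2}$. A second application of Krylov–Safonov gives the Hölder bound. ∎

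By comparison, $u$ is convex in $M$. Hence so is $\bar F$.

Call $w\in C^2(B_{4\rho})$ a *$\kappa$-flat solution* if $\mathcal E(w;4\rho)\le\kappa$ and the function $g=F(M+D^2w,\cdot)-\bar F(M)$ satisfies $|g|\le\kappa$ and $[g]_\gamma\le1$. The next lemma is the main nonlinear step.

**Lemma 8 (stability).** *For every $\eta>0$ there is $\kappa>0$ such that the following holds w.o.p. as $\rho\to\infty$. For all $\kappa$-flat solutions $w_1,w_2$ in $B_{4\rho}$, the field $\mathbf b[w_1,w_2]$ is $\eta$-homogenized on $Q_\rho$.*

*Proof.* It suffices to treat one $M$. Indeed, adding $\frac12x\cdot(M'-M)x$ turns a flat solution for a nearby $M'$ into a flat solution for $M$, so a finite cover gives uniformity. Write $u_k=u(2^k)$ and $A_k=A(2^k)$.

*Step 1: a limiting coefficient field.* By (3.1), w.o.p. (E3) applies to $u_{k+1}-u_k$ with radius $2^{k/2}$ and $a=2^{-k\alpha}$. Take $K=2^{k\alpha/2}$ and average over lattice translates. For each fixed $\ell$ we obtain
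$$\mathbb P\big[\mathcal E(u_{k+1}-u_k;\ell)>C2^{-k\alpha/2}\big]\le C2^{-k\beta}.$$
By Borel–Cantelli, almost surely $u_k$ converges modulo affine functions on every ball. By (E2), $D^2u_k$ is then almost surely bounded in $C^\gamma$ of every ball, and converges locally uniformly. So $A_k$ converges to a stationary coefficient field $A_\infty$. Let $\bar{\mathbf b}=\pi(A_\infty)$, where $\pi$ is the invariant mean of $A_\infty$.

*Step 2: choice of constants.* Fix a small $\nu>0$. By Lemma 5, choose $\mu$ with
$$\big\langle|\mu R_\mu^{A_\infty}A_\infty-\bar{\mathbf b}|\big\rangle<\nu.$$
Then choose $\ell$ with $e^{-c\ell\sqrt\mu}\le\nu$, where $c$ is the constant in (E1).

By Schauder's estimate and uniqueness, $\chi_k:=R_\mu^{A_k}A_k$ converges almost surely in $C^2_{\rm loc}$ to $R_\mu^{A_\infty}A_\infty$. By dominated convergence, we can therefore choose $K$ so that
$$Y_k(x):=|\mu\chi_k(x)-\bar{\mathbf b}|+\min\Big\{1,\ K^{-1}\sup_{B_{2\ell}(x)}\big(|D^2u_k|+|D^2\chi_k|\big)\Big\}$$
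satisfies $\langle Y_k\rangle<2\nu$ for all large $k$.

The number $\kappa$ will depend only on $\nu,\ell,K$. Given $\kappa$, fix $k$ so large that also $\langle|v(2^k)-\bar F(M)|^d\rangle<\kappa^d$.

With $k$ fixed, the fields $Y_k$ and $|v(2^k)-\bar F(M)|^d$ are continuous on $\mathbb R^d\times\Omega$, by the a priori bounds and uniqueness. Since $\Omega$ is compact, each is the uniform limit of its localizations. Lemma 4(a) thus shows that w.o.p.
$$\operatorname*{avg}_{B_\rho}Y_k\le3\nu,\qquad\operatorname*{avg}_{B_{4\rho}}|v(2^k)-\bar F(M)|^d\le2\kappa^d.\tag{3.2}$$
Also $\mathcal E(u_k;4\rho)\le C2^k\rho^{-2}\le\kappa$ for large $\rho$.

*Step 3: comparison at most points.* Assume (3.2), and let $\mathbf b=\mathbf b[w_1,w_2]$. Apply (E3) to $w_i-u_k$ with $a=C\kappa$. Outside a subset of $B_\rho$ of density at most $3\nu+C\kappa^\beta$, we have
$$Y_k(x)<1,\qquad\mathcal E(w_i-u_k;x,2\ell)\le\sqrt\kappa\quad(i=1,2).$$

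Fix such a point $x$. By (E2), $D^2u_k$ and $D^2w_i$ are bounded in $C^\gamma(B_\ell(x))$ by a constant $C(K,\ell)$ that does not depend on $k$. Interpolation gives $|D^2w_i-D^2u_k|\le C(K,\ell)\kappa^\beta$ on $B_\ell(x)$. Choose $\kappa$ so small that this implies $|\mathbf b-A_k|\le\nu/(1+K)$ on $B_\ell(x)$, and that the exceptional density is at most $4\nu$.

Let $\chi$ solve $\mu\chi-L_{\mathbf b}\chi=\mathbf b$ in $B_{2\rho}$ with zero boundary values. Then $|\mu\chi|\le C$. On $B_\ell(x)$,
$$(\mu-L_{\mathbf b})(\chi-\chi_k)=\mathbf b-A_k+(\mathbf b-A_k):D^2\chi_k=O(\nu).$$
By (E1), $|\mu\chi-\mu\chi_k|(x)\le C\nu$.

Hence the bounded function $\mathbf b+L_{\mathbf b}\chi-\bar{\mathbf b}=\mu\chi-\bar{\mathbf b}$ has average modulus at most $C\nu$ on $B_\rho$. Since $|\chi|\le C/\mu$, the lemma follows with $\nu=c\eta^{d+1}$. ∎

**Proposition 9.** *We have $D^2u\prec_\gamma1$, and $A(s)$ is regular at scale $s$. Uniformly in $t\ge s$,*
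$$A(t)-A(s)\prec s^{-\alpha}.\tag{3.3}$$

*Proof.* Fix $\delta>0$ and let $r$ be large. By (3.1), w.o.p. the following bounds hold on $B_{r^3}$ for all $\tau\in[r^\delta,r^3]$:
$$|u(\tau)-\tau\bar F|\le\tau^{1-\alpha},\qquad|v(\tau)-\bar F|+[v(\tau)]_\gamma\le\tau^{-\alpha}.$$
Let $t\in[r,r^3]$ and $E(\rho)=\mathcal E(u(t);\rho)$. We claim that w.o.p.
$$E(\rho)\le C\min(t,\rho^2)^{-\alpha}\qquad\text{for }r^\delta\le\rho\le4r.\tag{3.4}$$

The bound is immediate for $\sqrt t/2\le\rho\le r^3$. Now let $\rho\in[r^\delta,\sqrt t]$ be dyadic, with $E(\rho)\le\kappa$. Then $u(t)$ and $u(\rho^2)$ are both $\kappa$-flat solutions in $B_\rho$. Apply Lemma 8 and Lemma 6(b) to their difference. If $\kappa$ is small depending on $\theta$, we obtain
$$E(\theta\rho)\le16C_0E(\rho)+C_\theta\rho^{-2\alpha}.$$
Fix a dyadic $\theta\le1/16$ with $16C_0\theta^{2\alpha}\le1/2$. Iterating downward from $\rho\approx\sqrt t$ keeps $\rho^{2\alpha}E(\rho)$ bounded. In particular, the condition $E(\rho)\le\kappa$ persists while $\rho\ge r^\delta$. This proves (3.4).

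Taking $\rho=r^\delta$ in (3.4) and using (E2) gives $D^2u\prec_\gamma1$. Lemma 8, now with arbitrary $\eta$, shows that $\mathbf b[u(t),u(t')]$ is regular at scale $r$ for $t,t'\in[r,r^3]$. With $t=t'=r=s$, this is the assertion about $A(s)$.

Finally, let $t\in[s,2s]$. Apply Lemma 6(c) with $r=\sqrt s$ to $u(t)-u(s)-(t-s)\bar F$. It gives $D^2u(t)-D^2u(s)\prec s^{-\alpha}$. Summing over dyadic times proves (3.3). ∎

Let $\pi_t$ be the invariant mean of $A(t)$. Let $P_{t,t'}$ be the solution operator of $\partial_\tau z=L_Az$ from time $t$ to time $t'$. Put $\chi^s=R^{A(s)}_{s^{-2}}A(s)$.

**Proposition 10.** *The limit $\bar A=\lim_{t\to\infty}\pi_t(A(t))$ exists. Let $\bar P_t$ be the heat semigroup of $L_{\bar A}$.*

*(a) Uniformly in $t\ge s$,*
$$|\chi^s|\le Cs^2,\qquad D\chi^s\prec s,\qquad A(t)+L_{A(t)}\chi^s-\bar A\prec s^{-\beta}.\tag{3.5}$$

*(b) The field $A$ is regular at scale $\sqrt t/2$ around $(t,x)$.*

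*(c) For every $n$, w.o.p. the following holds for all $t'\in[t,4t]$ and all bounded Hölder functions $h$:*
$$\sup_{B_t}|P_{t,t'}h-\bar P_{t'-t}h|\le t^{-\beta}\Big(\sup_{B_{2t}}|h|+t^{\gamma/2}[h]_{\gamma,B_{2t}}\Big)+t^{-n}\sup_{\mathbb R^d}|h|.\tag{3.6}$$

*Proof.* (a) The maximum principle and Lemma 6(c) give $|\chi^s|\le Cs^2$, $D^2\chi^s\prec1$ and $D\chi^s\prec s$.

Let $\ell=\lceil s^{3/4}\rceil$. Mollify the localization $A(s)^\ell$ at scale $s^{-C}$, with $C$ large. We obtain a stationary coefficient field $\hat A$, with range of dependence at most $4\ell$, such that $|\hat A-A(s)|\le C/s$.

Let $R=s^{1+\delta}$. After rescaling by $4\ell$, (E4) provides a deterministic matrix $\bar A_s$ and a matrix-valued $w$ with
$$\hat A+L_{\hat A}w=\bar A_s\ \text{ in }B_R,\qquad\sup|w|\prec R^2(\ell/R)^{\alpha_0}.$$
For small $\delta$, it follows that in $B_R$
$$(s^{-2}-L_{\hat A})(\chi^s-s^2\bar A_s-w)=A(s)-\hat A+(A(s)-\hat A):D^2\chi^s-s^{-2}w\prec s^{-\beta}.$$
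By (E1) and stationarity, $s^{-2}\chi^s-\bar A_s\prec s^{-\beta}$. Together with (3.3), this gives (3.5) with $\bar A_s$ in place of $\bar A$.

Applying $\pi_t$ yields $|\pi_t(A(t))-\bar A_s|\le Cs^{-\beta}$ for all $t\ge s$. So the limit $\bar A$ exists, and (3.5) holds.

(b) For $t^\delta\le\rho\le\sqrt t/2$, use $\chi^s$ with $s=\sqrt\rho$.

(c) By (E1), we may cut $h$ off outside $B_{2t}$. Krylov–Safonov up to the initial time then controls the scaled Hölder norm of $P_{t,\cdot}h$ by the bracket in (3.6).

Let $\rho=t^{1/2+\delta}$. By (a), w.o.p. $A$ is $t^{-\beta}$-homogenized, with constant matrix $\bar A$, on $(t,4t]\times B_\rho(k)$ for all $k\in\mathbb Z^d\cap B_{2t}$. Apply Lemma 6(a) on these cylinders, with $\delta$ small. Near $k$, the caloric function in that lemma differs from $\bar P_{t'-t}h$ by at most $Ce^{-ct^{2\delta}}\sup|h|$, by (E1). ∎

## 4. Renormalization

**Proposition 11.** *Let $0\le e\le d/4$. Let $z$ be a stationary, tame solution of $\partial_tz-L_Az=g$ for $t\ge1$. Assume that $z(t)$ is $\sqrt t$-local and that $g\prec_\gamma t^{-1-e}$. Then there is a deterministic constant $\bar z$ such that*
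$$D^j(z-\bar z)\prec_\gamma t^{-e-j/2},\qquad j=0,1,2.$$

*Proof.* By Lemma 6(c) and Proposition 10(b), it suffices to show that $z-\bar z\prec t^{-e}$. By (E1), $z\prec1$, which settles the case $e=0$.

Let $e>0$, and suppose that $z-\bar z\prec t^{-a}$ for some constant $\bar z$ and some $a\in[0,e]$. For $t\le t'\le4t$, define the increment
$$I(t,t')=z(t')-\bar P_{t'-t}z(t).$$
It is $\sqrt t$-local. By (E1), $z(t')-P_{t,t'}z(t)\prec t^{-e}$. By Krylov–Safonov, the bracket in (3.6) is $\prec t^{-a}$ for $h=z(t)-\bar z$. Therefore
$$I(t,t')\prec t^{-a'},\qquad a'=\min(a+\beta,e).\tag{4.1}$$
If $g=0$, we may take $a'=a+\beta$.

Since $\langle I(t,t')\rangle=\langle z(t')\rangle-\langle z(t)\rangle$, the mean $\langle z(t)\rangle$ converges, with error $\prec t^{-a'}$. Rename its limit $\bar z$.

Put $I_0=z(1)$ and $I_k=I(2^{k-1},2^k)$. For $2^{N+1}\le T<2^{N+2}$, telescoping gives
$$z(T)=\sum_{k=0}^N\bar P_{T-2^k}I_k+I(2^N,T).$$
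The expectation of the sum is $\bar P_{T-2^N}\mathbb Ez(2^N)$. Since $\mathbb Ez(2^N)$ is periodic, this is exponentially close to $\langle z(2^N)\rangle$. Hence
$$z(T)-\bar z=\sum_{k=0}^N\bar P_{T-2^k}(I_k-\mathbb EI_k)+O_\prec(T^{-a'}).\tag{4.2}$$

By Lemma 4(b), the $k$th term has $L^p$ norm at most $CT^{-d/4}2^{k(d/4-a'+\delta)}$. So $z-\bar z\prec t^{-\min(a',d/4)}$. Starting from $a=0$, we reach $a=e$ in finitely many steps. ∎

### Derivatives in $M$

We claim that $\bar F$ is smooth, and that for all $k\ge0$ and $j\le2$,
$$D^2\partial_M^ku\prec_\gamma1,\qquad D^j\partial_M^k(v-\bar F)\prec_\gamma t^{-d/4-j/2}.\tag{4.3}$$
For $k=0$, this follows from Propositions 9 and 11 and from (3.1).

Assume it for all orders below $k$. Then $(\partial_t-L_A)\partial_M^ku$ involves only Hessians of lower-order $M$-derivatives of $u$, so it is $\prec_\gamma1$. By (E1), $\partial_M^ku\prec t$. Lemma 6(c) gives the first estimate, and hence $\partial_M^kA\prec_\gamma1$.

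Next, $(\partial_t-L_A)\partial_M^kv$ is a sum of terms $\partial_M^iA:D^2\partial_M^{k-i}v$ with $i\ge1$. Each is $\prec_\gamma t^{-1-d/4}$, so Proposition 11 applies with $e=d/4$. In particular, $\partial_M^k\langle v(t)\rangle$ converges locally uniformly in $M$. Its limit must be $\partial_M^k\bar F$. This proves the claim.

Applying $\pi_t$ to the identity $D_Mv=A+L_AD_Mu$ gives $\pi_t(D_Mv(t))=\pi_t(A(t))$. Letting $t\to\infty$, we find
$$\bar A=D\bar F(M).$$

### Proof of Theorem 2

(a) Take $z=v$, so that $g=0$, and use (4.1) with $a=d/4$. This gives $I_k\prec2^{-k(d/4+\beta)}$.

Decompose each $I_k-\mathbb EI_k$ by Lemma 4(b). After decreasing $\beta$, the corresponding sum (2.1) is at most $C2^{-k\beta}$. List all the pieces, for all $k$, as $\zeta_j(y;M)$. Each is continuous in $M$, uniformly in $y$ and $F$, and
$$\sum_j\ell_j^{d/2}\sup_{y,M}\|\zeta_j(y;M)\|_p<\infty.\tag{4.4}$$

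Let $\xi_M$ and $\sigma(M)$ be given by Lemma 4(c). Then $\|\xi_M(\varphi)\|_p\le C\|\varphi\|_{L^2}$, and $\sigma$ is continuous by (4.4). Since $\|\bar p_{T-2^k}-\bar p_T\|_{L^2}\le C2^kT^{-1-d/4}$, formula (4.2) yields
$$\big\|v(T,x)-\bar F(M)-\xi_M(\bar p_T(x-\cdot))\big\|_p\le CT^{-d/4-\beta}.\tag{4.5}$$
Both assertions of (a) follow.

(b) By (4.3), $D^2v$ is almost surely integrable over $t\ge1$, locally uniformly in $x$. So $u(t)$ converges in $C^2_{\rm loc}$, modulo affine functions, to a corrector $\phi$ with stationary Hessian.

Let $T=R^{2+\delta}$ with $\delta$ small. Modulo affine functions, $\phi-u(T)\prec R^2T^{-d/4}$ on $B_R$, which is $O(\omega_d(R))$ in $L^p$.

Now insert (4.5) into $u(T)-T\bar F=O(1)+\int_1^T(v-\bar F)\,dt$. The error contributes $C\int_1^Tt^{-d/4-\beta}dt\le C\omega_d(R)$. The times $t\le R^2$ contribute at most
$$C\Big\|\int_1^{R^2}\bar p_t\,dt\Big\|_{L^2}\le C\Big(\int_1^{R^2}\!\!\int_1^{R^2}(t+t')^{-d/2}\,dt\,dt'\Big)^{1/2}\le C\omega_d(R).$$
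For $t\ge R^2$, subtract from $\bar p_t(x-\cdot)$ its first-order Taylor polynomial at $x=0$. For $x\in B_R$ the remainder has $L^2$ norm at most $CR^2t^{-1-d/4}$. Its integral over $t\ge R^2$ is at most $C\omega_d(R)$. ∎

### Proof of Theorem 3(a)

Fix $s\in(1,2)$ and $d'\in(sd/2,d)$. In this proof $\beta$ may depend on $s$.

In the linear case, (E4) directly supplies the functions $\chi$ needed in Proposition 10(c). So (3.6) fails with probability at most $C\exp(-t^{d'/2})$. The indicator of the failure event has $\|\cdot\|_{(s)}$ norm at most $Ct^{-d'/(2s)}\le Ct^{-d/4-\beta}$. Since $v$ is bounded, this event contributes at most that amount to $I(t,t')$.

A maximum over $t^C$ variables costs only a power of $\log t$ in $\|\cdot\|_{(s)}$. Lemma 4(a),(b) also hold in this norm. Indeed, for centered $X$, the bound $\|X\|_{(s)}\le Ca$ is equivalent, up to constants, to
$$\log\mathbb Ee^{\tau X}\le C\big(|\tau a|^2+|\tau a|^{s/(s-1)}\big)\qquad(\tau\in\mathbb R).$$
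As $s/(s-1)\ge2$, independent centered variables therefore satisfy $\|\sum X_i\|_{(s)}^2\le C\sum\|X_i\|_{(s)}^2$.

For $z=v$, the proofs of (4.1), (4.2) and (4.5) use nothing else about the norm. So (4.5) and the bound on $\xi_M$ hold in $\|\cdot\|_{(s)}$. Since $v(t)=P_tA:M$, the first assertion follows. For the second, insert (4.5) into $\chi=\int_0^\infty e^{-t/R^2}(P_tA-\bar A)\,dt$ and compute as above. ∎

## 5. The Dirichlet problem

In this section $n=\min(d,4)$ and $e=(n-2)/4$.

### 5.1 The third-order corrector

For $\Gamma=(\Gamma_1,\dots,\Gamma_d)\in(\mathbb S^d)^d$, let $q(t,y;M,\Gamma)$ solve
$$\partial_tq=L_Aq+2\sum_{i,j}A_{ij}\,\partial_iD_Mu:\Gamma_j,\qquad q(0)=0.\tag{5.1}$$
It is linear in $\Gamma$. As in Lemma 7, the fields $q$ and $\dot q:=\partial_tq$ and their $M$-derivatives are tame and $\sqrt t$-local.

Integrating (4.3) in time gives $D\partial_M^ku\prec_\gamma1$. Then (E1) and Lemma 6(c) give $D^2\partial_M^kq\prec_\gamma1$, by induction on $k$. Differentiating (5.1) in time, and using $\partial_tA\prec_\gamma t^{-1-d/4}$, we obtain
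$$\partial_t\dot q-L_A\dot q=2\sum_{i,j}A_{ij}\,\partial_iD_Mv:\Gamma_j+O_{\prec_\gamma}(t^{-1-d/4}).\tag{5.2}$$
The right side and its $M$-derivatives are $\prec_\gamma t^{-1-e}$. By Proposition 11 and induction on $k$,
$$\partial_M^k\dot q\prec1,\qquad D^j\big(\partial_M^k\dot q-c_k\big)\prec_\gamma t^{-e-j/2}\quad(j\le2),\tag{5.3}$$
for some deterministic constants $c_k$.

We need a better rate for the mean of $\dot q$. For $d=2$, this improvement is what removes the logarithm.

**Lemma 12.** *Let $h$ be stationary, tame and $\sqrt t$-local, with $h\prec1$ and $Dh\prec t^{-1/2}$. Then*
$$\pi_t(h)=\langle h\rangle+O(t^{-\beta}),\qquad\pi_t(hA(t))=\langle h\rangle\bar A+O(t^{-\beta}).$$

*Proof.* Let $H$ be stationary and tame, with $D^iH\prec t^{-i/4}$ for $i\le2$. With $s=t^{1/8}$, (3.5) gives $H(A(t)-\bar A)+L_{A(t)}(H\chi^s)\prec t^{-\beta}$. By Lemma 5,
$$\pi_t\big(H(A(t)-\bar A)\big)=O(t^{-\beta}).\tag{5.4}$$
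Taking $H=\bar P_{\sqrt t}h=h+O_\prec(t^{-1/4})$ reduces the second assertion to the first.

Now let $w=\int_{\sqrt t}^{t^2}\bar P_\tau h\,d\tau$. The entries of $D^2w$ are admissible in (5.4), and $\pi_t(L_{A(t)}w)=0$. Hence $\pi_t(L_{\bar A}w)=O(t^{-\beta})$. On the other hand, by Lemma 4(b),
$$L_{\bar A}w=\bar P_{t^2}h-\bar P_{\sqrt t}h=\langle h\rangle-h+O_\prec(t^{-1/4}).$$
This proves the first assertion. ∎

Let $\tau\in[t,2t]$. We apply $\pi_t$ to (5.2) at time $\tau$ and estimate each term.

- By (3.3) and (5.3), $\pi_t(L_{A(\tau)}\dot q)=\pi_t\big((A(\tau)-A(t)):D^2\dot q\big)=O(t^{-1-e-\beta})$.
- The field $h=t^{1+e}\partial_iD_Mv(\tau):\Gamma_j$ satisfies the hypotheses of Lemma 12. It has mean zero, being a derivative of a stationary field. With (3.3), this shows that $\pi_t$ of the right side of (5.2) is $O(t^{-1-e-\beta})$.

Integrating in time gives $\pi_t(\dot q(\tau)-\dot q(t))=O(t^{-e-\beta})$. Lemma 12, applied to $t^e(\dot q-\langle\dot q\rangle)$, lets us replace $\pi_t$ by $\langle\cdot\rangle$ here. Summing over dyadic times, we conclude that
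$$\langle\dot q(t)\rangle=\mathbf c(M,\Gamma)+O(t^{-e-\beta})\tag{5.5}$$
for a function $\mathbf c$ that is continuous in $M$ and linear in $\Gamma$.

### 5.2 Proof of Theorem 1

Since $\bar F$ is smooth, convex and uniformly elliptic, $\bar u\in C^\infty(\bar U)$. Extend $M(x)=D^2\bar u(x)$ smoothly to a neighborhood of $\bar U$. Fix a small $\delta\in(0,1/12)$, and set
$$r=\varepsilon^{-1+\delta},\qquad T=r^2.$$

*Step 1: the expansion.* Put $\tilde u=u(T)-T\bar F$ and $\tilde q=q(T)-T\langle\dot q(T)\rangle$. Integrating (4.3) and (5.3) in time gives
$$\tilde u,\ D\tilde q\prec r^{2-n/2},\qquad\tilde q\prec r^{3-n/2},\qquad D\tilde u,\ D^2\tilde u,\ D^2\tilde q\prec1.$$
The same bounds hold for all derivatives in $(M,\Gamma)$. By tameness, they also hold for suprema over bounded $(M,\Gamma)$ and $|y|\le C/\varepsilon$.

Define
$$V(x)=v\big(T,\tfrac x\varepsilon;M(x)\big)-\bar F(M(x)),\qquad S(x)=V(x)+\varepsilon\,\dot q\big(T,\tfrac x\varepsilon;M(x),DM(x)\big).$$
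By (4.3) and (5.3), $\|S\|_{C^2}\prec r^{-1}(\varepsilon r)^{-2}=\varepsilon^{1-3\delta}$.

Let $\hat S$ be the mollification of $S$ by an even kernel at scale $\varepsilon^{1/2}$, and let $Z=\mathcal G\hat S$. By standard mollifier bounds and Schauder's estimate,
$$\sup|\hat S-S|\prec\varepsilon^{2-3\delta},\qquad\|Z\|_{C^3}\prec\varepsilon^{1-3\delta},\qquad\|Z\|_{C^5}\le C\|\hat S\|_{C^{3,1/2}}\prec\varepsilon^{1/4-3\delta}.$$
We work on the event $\|Z\|_{C^5}\le1$, which holds w.o.p. Put $\hat M=M+D^2Z$ and
$$W=\bar u+Z+\varepsilon^2\tilde u\big(\tfrac x\varepsilon;\hat M\big)+\varepsilon^3\tilde q\big(\tfrac x\varepsilon;\hat M,D\hat M\big).$$
In the next formula, spatial derivatives of $\tilde u$ and $\tilde q$ are taken in the fast variable. The chain rule gives
$$\partial_{ij}W=\hat M_{ij}+\partial_{ij}\tilde u+\varepsilon\big(\partial_iD_M\tilde u:\partial_j\hat M+\partial_jD_M\tilde u:\partial_i\hat M+\partial_{ij}\tilde q\big)+O_\prec(\varepsilon^2r^{2-n/2}).$$

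Expand $F$ at $\hat M+D^2\tilde u$, and use (1.1) and (5.1):
$$F\big(D^2W,\tfrac x\varepsilon\big)=v\big(T,\tfrac x\varepsilon;\hat M\big)+\varepsilon\,\dot q\big(T,\tfrac x\varepsilon;\hat M,D\hat M\big)+O_\prec(\varepsilon^2r^{2-n/2}).$$
Expanding in $Z$, the first two terms on the right equal
$$f+D\bar F(M):D^2Z+S+O_\prec(\varepsilon^{2-6\delta})=f+O_\prec(\varepsilon^{2-6\delta}).$$
Also $W-\bar u-Z\prec\varepsilon^2r^{2-n/2}$, uniformly on $\bar U$. Comparing $u^\varepsilon$ with $W$ therefore gives
$$\sup_U|u^\varepsilon-\bar u-\mathcal GS|\prec\varepsilon^{n/2+\delta(2-n/2)}+\varepsilon^{2-6\delta}.\tag{5.6}$$
The exceptional event is harmless, because the left side is deterministically at most $C\varepsilon^{-C}$.

If $d\ge4$, then $S-\varepsilon\mathbf c(M,DM)\prec r^{-2}+\varepsilon r^{-1}$. Since $\delta$ is arbitrary, the theorem follows in this case.

*Step 2: the third-order term for $d=2,3$.* In these dimensions $\mathcal G$ maps $L^2$ into $H^2\subset C^{1/2}$. So its kernel satisfies
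$$\|\mathcal G(x,\cdot)-\mathcal G(x',\cdot)\|_{L^2}\le C|x-x'|^{1/2}.$$
By Kolmogorov's criterion, for any random field $h$,
$$\Big\|\int_U\varphi h\Big\|_p\le C_pa\|\varphi\|_{L^2}\ \text{ for all }p,\varphi\quad\Longrightarrow\quad\big\|\|\mathcal Gh\|_{C^{1/4}}\big\|_p\le C_p'a\ \text{ for all }p.\tag{5.7}$$

Split
$$\varepsilon(\dot q-\mathbf c)=\varepsilon(\dot q-\mathbb E\dot q)+\varepsilon(\mathbb E\dot q-\langle\dot q\rangle)+\varepsilon(\langle\dot q\rangle-\mathbf c).$$
By (5.3) and Lemma 4(b), the first term satisfies the hypothesis of (5.7) with $a=\varepsilon^{d/2+\delta/2}$. The second is $\prec\varepsilon r^{-d/2}$, by periodicity and the gradient bound in (5.3). The third is $O(\varepsilon r^{1-d/2-2\beta})$, by (5.5).

For small $\delta$, all three contribute $o(\varepsilon^{d/2})$. Thus (5.6) becomes
$$\Big\|\sup_U|u^\varepsilon-\bar u-\varepsilon u_1-\mathcal GV|\Big\|_p=o(\varepsilon^{d/2}).$$

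*Step 3: the fluctuations.* By (4.5) and the ABP estimate, for small $\delta$ we may replace $V$, with error $o(\varepsilon^{d/2})$, by
$$\tilde V(x)=\xi_{M(x)}\big(\bar p_T^{M(x)}(x/\varepsilon-\cdot)\big).$$
Here the superscript records the dependence of the heat kernel on $M$. We have $\int_U\varphi\tilde V=\sum_j\int X_j(y)\,dy$, where
$$X_j(y)=\int_U\varphi(x)\,\bar p_T^{M(x)}(x/\varepsilon-y)\,\zeta_j(y;M(x))\,dx.$$

The field $X_j$ has radius $\ell_j$, and all the heat kernels are dominated by a single Gaussian of variance $CT$. Lemma 4(a), Young's inequality and (4.4) give
$$\Big\|\int_U\varphi\tilde V\Big\|_p\le C\varepsilon^{d/2}\|\varphi\|_{L^2}.$$
By (5.7), this proves the moment bound, and the tightness of $\varepsilon^{-d/2}\mathcal G\tilde V$ in $C(\bar U)$.

To identify the limit, the same bounds allow us to take $\varphi\in C_c(U)$ and to keep only finitely many $j$. Since $\varepsilon\sqrt T\to0$, Lemma 4(a) lets us replace $X_j(y)$ by $\varepsilon^d\varphi(\varepsilon y)\zeta_j(y;M(\varepsilon y))$, with error $o(\varepsilon^{d/2})$. By the central limit theorem for bounded, finitely dependent arrays, $\varepsilon^{-d/2}\int\varphi\tilde V$ converges in law to a centered Gaussian of variance $\int\varphi^2\sigma(M)^2$. Taking for $\varphi$ linear combinations of the kernels $\mathcal G(x,\cdot)$ completes the proof. ∎

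## 6. The invariant measure

We prove Theorem 3(b). Let $P(t,x,y)$ be the kernel of $P_t$. We use the following facts from [AFL, Corollary 1.3, Theorem 1.4, Propositions 2.2 and 2.4, §5.1].

- The density $m$ is stationary and invariant under $P_t$. It has bounded moments of all orders, $\langle m\rangle=1$, and $\langle mA\rangle=\bar A$.
- Deterministically, $P(t,x,y)\le C\max(1,t^{-d/2})\,e^{-|x-y|^2/(Ct)}$.
- $\sup_xP(t,x,y)\prec t^{-d/2}$.

Put $n_t=\bar P_t(m-1)$. We improve the exponent $a\in[0,d/2]$ in
$$n_{r^2}\prec r^{-a}.\tag{6.1}$$
By the moment bounds, (6.1) holds with $a=0$.

*Step 1: local approximations of $m$.* Let $t=r^2$ and $\mathcal K=P_t-\bar P_t$. For a large fixed integer $J$, define
$$m_r(y)=\sum_{j=0}^{J-1}\int\big(\mathcal K^jP(t,\cdot,y)\big)(x)\,dx.$$
By the Gaussian bound and the maximum principle, $m_r$ is stationary and $r$-local.

Let $\nu$ be a signed measure, possibly random, supported in $B_r(y)$ and of total variation at most $C$. Set $h_j=\mathcal K^jP_t\nu$. Then $|h_j(x)|\le Ce^{-|x-y|^2/(Ct)}$ for $j\le J$. Invariance of $m$ gives
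$$\int mh_j=\int mP_th_j=\int h_j+\int n_th_j+\int mh_{j+1}.$$
Summing over $j$, we obtain
$$\int(m-m_r)\,d\nu=\sum_{j<J}\int n_th_j+\int mh_J.$$

By Krylov–Safonov, $\sup|h_{j+1}|+t^{\gamma/2}[h_{j+1}]_\gamma\le C\sup|h_j|$. So (3.6) shows that, for any $N$, w.o.p.
$$\sup|h_{j+2}|\le Ct^{-\beta}\sup|h_j|+t^{-N}.$$
Fix $J$ with $\beta\lfloor J/2\rfloor\ge d$. Then (6.1) yields
$$\int(m-m_r)\,d\nu\prec r^{-a-b}\qquad\text{whenever }\sup|P_t\nu|\prec r^{-d-b},\ 0\le b\le1.\tag{6.2}$$
Taking $\nu=\delta_y$ gives $m-m_r\prec r^{-a}$.

*Step 2: a gain for the commutator.* Let $\theta_r$ be an even mollifier at scale $\sqrt r$. Put $\theta=\theta_r(\cdot-y)$ and $s=r^{1/4}$, and take $\nu=\theta(A-\bar A)\,dx$.

By (3.5), $\theta(A-\bar A)=g-L_A(\theta\chi^s)$ with $\|g\|_{L^1}\prec r^{-\beta}$. The kernel bound gives $P_tg\prec r^{-d-\beta}$, and $P_\tau(\theta\chi^s)\prec r^{-d}s^2$ for $\tau\in[t/2,t]$. By Lemma 6(c),
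$$P_tL_A(\theta\chi^s)=L_AP_t(\theta\chi^s)\prec r^{-d-2}s^2.$$
In view of the Gaussian tails, $\sup|P_t\nu|\prec r^{-d-\beta}$. The same bound holds at time $4t$. So (6.2) gives
$$\theta_r*\big((m-m_{r'})(A-\bar A)\big)\prec r^{-a-\beta},\qquad r'\in\{r,2r\}.\tag{6.3}$$

Set $\Xi_r=(m_{2r}-m_r)(A-\bar A)$. This field is $r$-local, with $\Xi_r\prec r^{-a}$ and $\theta_r*\Xi_r\prec r^{-a-\beta}$. Applying Lemma 4(b) to both fields gives
$$\Big\|\int\Phi:(\Xi_r-\mathbb E\Xi_r)\Big\|_p\le Cr^{d/2-a+\delta}\big(r^{-\beta}\|\Phi\|_{L^2}+\|\Phi-\theta_r*\Phi\|_{L^2}\big).\tag{6.4}$$

*Step 3: the bootstrap.* Take $\Phi=R^2D^2\bar p_{R^2}(x-\cdot)$, and let $R'\in[R,2R)$ be dyadic. With $r$ running over dyadic numbers, write
$$\Xi=m_1(A-\bar A)+\sum_{1\le r<R'}\Xi_r+(m-m_{R'})(A-\bar A).$$
For $r\le R'$, the $L^1$ and $L^2$ norms of $\Phi-\theta_r*\Phi$ are at most $Cr^{-1/2}$ times those of $\Phi$. Use Lemma 4(b) for the first term, (6.4) for the sum, and (6.3) together with Step 1 for the last term. The periodic function $\mathbb E\Xi$ contributes an exponentially small amount. We obtain
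$$\int\Phi:\Xi\prec R^{-a'},\qquad a'=\min(a+\beta,d/2).$$

The adjoint equation for $m$ gives
$$\partial_tn_t(x)=-\int\Xi:D^2\bar p_t(x-\cdot),\tag{6.5}$$
and $n_t\to0$ in $L^p$ by the ergodic theorem. Integrating from $R^2$ to infinity proves (6.1) with $a'$ in place of $a$. After finitely many steps, $a=d/2$.

*Step 4: the sharp bound and the limit.* Let $\mathcal T=H^{1/4}\cap L^{3/2}$, and let $\Phi\in\mathcal T\cap L^1$ with $\|\Phi\|_{\mathcal T}\le1$. Then
$$\|\Phi_R-\theta_r*\Phi_R\|_{L^2}\le C(\sqrt r/R)^{1/4},\qquad\|\Phi_R\|_{L^{3/2}}\le R^{d/6}.$$

As a map into $L^p(\mathbb P)$, testing against $\Xi_r-\mathbb E\Xi_r$ has norm at most $Cr^{-d/2+\delta}$ on $L^1$ and $Cr^\delta$ on $L^2$. By interpolation, its norm on $L^{3/2}$ is at most $Cr^{-d/6+\delta}$. Combining this with (6.4) gives
$$\Big\|\int\Phi_R:(\Xi_r-\mathbb E\Xi_r)\Big\|_p\le Cr^\delta\min\Big\{r^{-\beta}+\big(\sqrt r/R\big)^{1/4},\ (R/r)^{d/6}\Big\}\le Cr^{-\beta/2}.$$
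For the last inequality, use the first entry when $R\ge r^{3/4}$ and the second otherwise.

This bound is summable over dyadic $r$, uniformly in $R$. Hence the maps $\Phi\mapsto\int\Phi_R:(\Xi-\mathbb E\Xi)$ extend to uniformly bounded maps $\mathcal T\to L^p(\mathbb P)$. By Lemma 4(b),(c), each partial sum converges in law to a white noise. Since the tails are uniformly small, so does the full sum. Call its limit $\mathbf W$.

Finally, let $\varphi\in C_c^\infty$. Integrating (6.5) and centering gives
$$\int(\varphi-\bar P_T\varphi)(m-\mathbb Em)=\int\mathcal R(\varphi-\bar P_T\varphi):(\Xi-\mathbb E\Xi).$$
The singular integral $\mathcal R$ is bounded on $\mathcal T$ and commutes with dilations. Letting $T\to\infty$, we find
$$\int\varphi_R\,(m-\mathbb Em)=\int(\mathcal R\varphi)_R:(\Xi-\mathbb E\Xi).$$
By mollification, this identity extends to all bounded, compactly supported $\varphi\in H^{1/4}$. This proves the joint convergence.

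The indicator of the unit cube is such a function, and $mA=\Xi+m\bar A$. Over a cube of integer side, the averages of $\mathbb Em$ and $\mathbb E[mA]$ are exactly $1$ and $\bar A$. The bound $CR^{-d/2}$ follows. ∎
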